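\documentclass{amsart}
\usepackage{amssymb}

\newtheorem{thm}{Theorem}[section]
\newtheorem{lemma}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{thmA}{Theorem}
\newtheorem{corA}[thmA]{Corollary}
\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}

\newcommand{\FF}{\mathcal{F}}
\newcommand{\PP}{\mathcal{P}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\e}{\mathbf{e}}
\newcommand{\RR}{\mathbf{R}}
\newcommand{\intr}{\operatorname{int}}
\newcommand{\dist}{\operatorname{dist}}
\newcommand{\HF}{\mathit{HF}_{\mathrm{red}}}

\begin{document}

\title{Punctures of leaves and exotic $\R^4$'s}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove that every end homeomorphic to $S^3\times[0,\infty)$ of a leaf of a $C^2$ codimension one foliation of a closed $5$-manifold is smoothly periodic, unless the leaf is non-proper and homeomorphic to $\R^4$. This extends a theorem of Meni\~no Cot\'on and Schweitzer to all non-periodic ends of this shape and to leaves of arbitrary topology. The result is sharp. An exotic $\R^4$ with non-periodic end is a leaf of a $C^\infty$ codimension one foliation, the statement fails in class $C^{1,0}$, and in high codimension every manifold is a leaf of a $C^\infty$ foliation of a closed manifold.
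\end{abstract}

\maketitle

\section*{Introduction}

An end of a $4$-manifold can be topologically a product $S^3\times[0,\infty)$ while its smooth structure never repeats itself. The first examples were found by C.H.~Taubes \cite{Taubes}. The ends of a leaf in a closed manifold, on the other hand, are forced to accumulate. C.~Meni\~no Cot\'on and P.A.~Schweitzer \cite{MS1} played these facts against each other. They defined a class $\mathcal Y$ of smoothings of finitely punctured, simply connected, closed $4$-manifolds, each with a \emph{Taubes like} end, and proved that no member of $\mathcal Y$ is a leaf of a $C^2$ codimension one foliation. They conjectured that a $4$-manifold with an isolated Taubes like end is never a leaf, in any codimension.

We begin with the statements. A \emph{puncture} of an $n$-manifold is an end with a closed neighborhood homeomorphic to $S^{n-1}\times[0,\infty)$. Smooth periodicity is recalled in Definition~\ref{d:periodic}. Ambient manifolds are always closed and connected.

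\begin{thmA}\label{main}
Let $L$ be a leaf of dimension $n\geq3$ of a $C^2$ codimension one foliation of a closed manifold. Then every puncture of $L$ is smoothly periodic, unless $L$ is a non-proper leaf homeomorphic to $\R^n$.
\end{thmA}

Nothing is assumed about the fundamental group of $L$, its other ends, its holonomy or its properness.

\begin{corA}\label{cor}
Consider leaves of $C^2$ codimension one foliations of closed $5$-manifolds.
\begin{enumerate}
\item A $4$-manifold that has a Taubes like end and is not homeomorphic to $\R^4$ is not a leaf.
\item Among all smoothings of finitely punctured closed topological $4$-manifolds, other than smoothings of $\R^4$, only countably many diffeomorphism types are leaves.
\item \textup{(The main theorem of \cite{MS1}.)} No member of $\mathcal Y$ is a leaf.
\end{enumerate}
\end{corA}

Every punctured $4$-manifold has uncountably many smoothings \cite{Gompf}, so (2) excludes most of them. The next two theorems show that the exception, the regularity and the codimension in Theorem~\ref{main} are all needed.

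\begin{thmA}\label{exotic}
There is an exotic $\R^4$, denoted $\RR_*$, which embeds in the standard $\R^4$, whose end is not smoothly periodic, and which has the following properties.
\begin{enumerate}
\item Some closed $5$-manifold has a $C^\infty$ codimension one foliation with one compact leaf and all other leaves diffeomorphic to $\RR_*$.
\item The manifold $\C P^2\#\RR_*$ is a leaf of a $C^{1,0}$ codimension one foliation of a closed $5$-manifold, but of no $C^2$ one.
\end{enumerate}
\end{thmA}

\begin{thmA}\label{all}
For each $n\geq 1$ there is a closed manifold $M_n$ such that every connected smooth $n$-manifold without boundary is diffeomorphic to a proper leaf of a $C^\infty$ foliation of $M_n$.
\end{thmA}

Thus the conjecture of \cite{MS1} holds for $C^2$ foliations of codimension one, except possibly for smoothings of $\R^4$, and it is false in high codimension. Theorem~\ref{exotic} also answers the question, recorded as open in \cite{MS1}, whether an exotic $\R^4$ can be a leaf.

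Let us place these results in the history of the subject. J.~Sondow \cite{Sondow} asked which manifolds are leaves in compact manifolds. All open surfaces are \cite{CC2}. Non-leaves in codimension one were found by E.~Ghys \cite{Ghys} and by T.~Inaba, T.~Nishimori, M.~Takamura and N.~Tsuchiya \cite{INTT}. In arbitrary codimension there are obstructions on the quasi-isometry type \cite{AH}, and every manifold is a leaf of a compact lamination \cite{AB}. Some codimension one non-leaves are known to be leaves in codimension two \cite{Menino}. To our knowledge, Sondow's question for diffeomorphism types in unrestricted codimension was open; Theorem~\ref{all} settles it.

The closest predecessor of Theorem~\ref{main} is the sequel \cite{MS2} to \cite{MS1}. Besides $C^{1,0}$ non-leaves with infinitely many ends, it contains two $C^2$ criteria. The first says that the ends of a \emph{proper} leaf with \emph{finitely many} ends are periodic. The second excludes a non-periodic end that is diffeomorphic to only finitely many other ends, provided that every realization of the manifold as a leaf has a product neighborhood. For punctures, Theorem~\ref{main} removes all of these hypotheses. It applies, for example, to every non-periodic smoothing of $S^3\times\R$, and to an infinite connected sum of copies of one non-periodic exotic $\R^4$.

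It was observed in \cite{MS1} that an exotic $4$-sphere would give exotic $\R^4$'s as leaves. Such spheres have just been announced, and A.~Verjovsky \cite{Verjovsky} deduces, conditionally on that announcement, that some large exotic $\R^4$'s cover closed manifolds. We make no use of this. Our example is built from the slice $\R^4$'s of \cite{DF,BG,EHL}.

The paper has four sections.
\begin{itemize}
\item The first recalls periodic ends and constructs $\RR_*$.
\item The second, which uses only foliation theory, proves Theorem~\ref{main} and derives Corollary~\ref{cor}.
\item The third constructs the foliations of Theorems~\ref{exotic} and~\ref{all}.
\item The last gives an application to covering spaces and lists what remains open.
\end{itemize}

\section{Exotic structures on $\R^4$}

\begin{defn}\label{d:periodic}
A puncture $\e$ of a smooth $n$-manifold is \emph{smoothly periodic} if it has a neighborhood $N$ homeomorphic to $S^{n-1}\times(0,\infty)$ and a smooth embedding $h:N\to N$, preserving $\e$, such that the sets $h^k(N)$ form a neighborhood basis of $\e$.
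\end{defn}

Following \cite{MS1}, a puncture of a $4$-manifold is \emph{Taubes like} if some finite end sum of copies of it is diffeomorphic to the end of a smoothing of a punctured closed simply connected manifold with a definite, non-diagonalizable intersection form. By Taubes' theorem \cite{Taubes}, such an end is not smoothly periodic \cite[\S1]{MS1}. The class $\mathcal Y$ has two parts. One consists of the finitely punctured simply connected closed manifolds, not homeomorphic to $\R^4$, that have a Taubes like end. The other consists of certain Taubes like $\R^4$'s with finite Taylor index \cite{Taylor}.

Let $H$ be the self-plumbed $2$-handle with one positive double point, with framed attaching circle $c$ and framed double point loop $a$. We recall from \cite{GS} that $H\cong S^1\times B^3$ with $a=S^1\times\{*\}$, and that $c$ is null-homotopic in $H$. Attaching a $2$-handle along $a$ turns $(H,c)$ into $B^4$ with a $0$-framed unknot, that is, into a standard $2$-handle.

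Let $E$ be the exterior in $B^4$ of a smooth slice disk of a non-trivial knot, and let $\mu\subset\partial E$ be the $0$-framed meridian. Take copies $H_1,H_2,\dots$ of $H$, attach $H_1$ to $\mu$, and attach $H_{i+1}$ to the loop $a_i\subset\partial H_i$. The interior $\RR$ of the union is homeomorphic to $\R^4$ \cite{Freedman}. It embeds in $\R^4$, since a Casson handle embeds in a standard handle.

Write $\HF$ for reduced Heegaard Floer homology with $\Z/2$ coefficients. All $\mathrm{spin}^c$ structures below are restricted from the unique one on $\RR$. The next result concerns the end Floer homology of S.~Gadgil \cite{Gadgil}.

\begin{thm}[Eli, Hom and Lidman {\cite[Theorem 1.1 and its proof]{EHL}}]\label{t:EHL}
The manifold $\RR$ is not diffeomorphic to $\R^4$. It has an exhaustion by compact domains $K_i$ with connected boundaries such that the maps
\[
F_{ij}:\HF(\partial K_i)\to\HF(\partial K_j)
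\]
induced by the cobordisms $K_j\setminus\intr K_i$ form a direct system with infinite dimensional limit.
\end{thm}

From now on the slice disk is $\alpha\times I\subset B^3\times I$, where $\alpha\subset B^3$ is an arc tied in a trefoil. Its boundary is the square knot. This choice has the following use.

\begin{lemma}\label{l:collar}
Let $W'$ be obtained by gluing $E$ to a $4$-manifold $W$, identifying a tubular neighborhood of $\mu$ with a solid torus in $\partial W$. Then $W'$ embeds in the union of $W$ and an external collar, by the identity on $W$.
\end{lemma}

\begin{proof}
The $1$-twist spin of $\alpha$ is an unknotted $2$-sphere in $S^4$ \cite{Zeeman}, and it meets a suitable $4$-ball in our slice disk. So $E$ embeds in the exterior $S^1\times B^3$ of that sphere. It meets the boundary in a solid torus $S^1\times D^2$ with core $\mu$. Finally, $S^1\times B^3$ is a collar on this solid torus.
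\end{proof}

Let $a'\subset\partial H$ be a framed parallel copy of $a$. Form
\[
Q=H\cup_{a'=\mu}E
\]
by identifying tubular neighborhoods according to the framings. The circles $a$ and $c$ lie in $\partial Q$, and $c$ is null-homotopic in $Q$. Since $H$ is a collar on the neighborhood of $a'$, the pair $(Q,a)$ is diffeomorphic to $(E,\mu)$. In particular $a$ normally generates $\pi_1Q$.

Attach a $2$-handle to $H$ along $a$. In the boundary of the resulting ball, $a'\cup c$ is a $0$-framed unlink. This ball is therefore a $2$-handle attached to $E$ along $\mu$, and it fills $E$ to $B^4$. Hence
\begin{equation}\label{eq:handle}
(Q\cup_a\text{$2$-handle},\ c)\ \text{ is a standard $2$-handle.}
\end{equation}

Let $X$ be the compact oriented $4$-manifold obtained from $Q$ by gluing the neighborhood of $a$ to that of $c$, as successive stages of a Casson handle are glued. It has an infinite cyclic cover $\widetilde X=\bigcup_{i\in\Z}Q_i$, in which $a_i$ is identified with $c_{i+1}$. Define
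\[
\RR_*=\intr\widetilde X .
\]
Since $\widetilde X$ contains $S=Q_0\cup H_1\cup H_2\cup\cdots$ and $\intr S=\RR$, we have $\RR\subset\RR_*$.

\begin{prop}\label{p:Rstar}
\begin{enumerate}
\item $\RR_*$ is homeomorphic to $\R^4$.
\item For each compact $K\subset\RR$ there is a smooth embedding $\RR_*\to\RR$ equal to the identity on $K$.
\item $\RR_*$ is exotic, and its end is not smoothly periodic.
\end{enumerate}
\end{prop}

\begin{proof}
(1) Put $X_m=Q_{-m}\cup\dots\cup Q_m$. Repeated use of \eqref{eq:handle} shows that a $2$-handle attached along $a_m$ turns $X_m$ into $B^4$. So $H_k(X_m)=0$ for $k\geq2$, and $a_m$ normally generates $\pi_1(\partial X_m)$.

The group $\pi_1Q_i$ dies in $Q_i\cup Q_{i+1}$. Hence $\widetilde X$ and the right tail $\bigcup_{i>m}Q_i$ are simply connected, and $\widetilde X$ is contractible. Likewise, the group of the left tail $\bigcup_{i<-m}Q_i$ is normally generated by $a_{-m-1}=c_{-m}$.

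Slightly shrunken copies of the $X_m$ exhaust $\RR_*$. The complement of such a copy is homotopy equivalent to the union of $\partial X_m$ and the two tails. In this union the right tail kills $a_m$, hence $\pi_1(\partial X_m)$, hence $c_{-m}$, and hence the group of the left tail. So $\RR_*$ is contractible and simply connected at infinity. By Freedman's theorem \cite{Freedman} it is homeomorphic to $\R^4$.

(2) Let $S^+=S\cup(\partial S\times[0,\infty))$. To obtain $\widetilde X$ from $S$, we first glue copies of $E$ along the locally finite family $a_1',a_2',\dots$, and then glue $Q_{-1},Q_{-2},\dots$ in turn. Each piece is a copy of $E$ glued along $\mu$. By Lemma~\ref{l:collar}, the inclusion $S\subset S^+$ extends step by step, each time using an external collar of the previous image. This embeds $\RR_*$ in $S^+$. There is a diffeomorphism $S^+\to\intr S$ that is the identity on $K$, and (2) follows.

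(3) If $\RR_*$ were standard, then by (2) every compact subset of $\RR$ would lie in a smooth ball in $\RR$. Then $\RR$ would be standard, contrary to Theorem~\ref{t:EHL}.

Suppose now that the end of $\RR_*$ is periodic, with $h:N\to N$ as in Definition~\ref{d:periodic}. Choose a smooth closed connected hypersurface $Y$ separating the two ends of $N$. Choose also a relatively compact open set $N_0\subset N$ that contains $Y$ and is homeomorphic to $S^3\times\R$. Let $d$ be the total dimension of $\HF(Y)$, summed over all $\mathrm{spin}^c$ structures. It is finite and independent of the orientation. By Theorem~\ref{t:EHL} there is an $i$ such that $F_{ij}$ has rank greater than $d$ for all $j>i$.

Take $k$ with $h^k(N)\cap K_i=\emptyset$, and apply (2) with $K=K_i$. We obtain copies $Y'\subset N_0'$ of $Y\subset N_0$ in $\RR\setminus K_i$, where $Y'$ separates $K_i$ from infinity. For large $j$ they lie in the interior of $W=K_j\setminus\intr K_i$, and $Y'$ splits $W$ into two cobordisms.

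The Mayer--Vietoris map $H^1(Y')\to H^2(W)$ factors through $H^2_c(N_0')=0$. So a $\mathrm{spin}^c$ structure on $W$ is determined by its restrictions to the two pieces. The composition law \cite[Theorem 3.4]{OS} expresses the composite of the maps of the two pieces as a sum over the structures with the given restrictions, and here the sum has one term. Thus $F_{ij}$ factors through $\HF(Y')$ and has rank at most $d$, a contradiction.
\end{proof}

\section{Punctures and codimension one foliations}

\subsection{Notation and a criterion}
Let $\FF$ be a $C^2$ codimension one foliation of a closed manifold $M$. Let $\e$ be a puncture of a leaf $L$ of dimension $n\geq3$. Fix a closed neighborhood $V$ of $\e$, identified topologically with $S^{n-1}\times[0,\infty)$, and put $V_r=S^{n-1}\times[r,\infty)$.

We may assume that $\FF$ is transversely oriented. Indeed, $V$ is simply connected, so it lifts to the transversely orienting cover. If the leaf containing the lift is homeomorphic to $\R^n$, then it has one end and so maps bijectively onto $L$.

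Let $\varphi_t$ be a smooth positively transverse flow. Projection along its orbits from one plaque to another is a local diffeomorphism. By Reeb's local stability, a compact simply connected subset of a leaf can be \emph{lifted} along the orbits to all nearby leaves. The finite differentiability of these maps is harmless, since a periodic structure of class $C^1$ can be smoothed on its compact quotient.

The limit set $Z=\bigcap_r\overline{V_r}\subset M$ is non-empty, compact and saturated. Hence either $L\cap Z=\emptyset$ or $L\subset Z$. We treat the two cases separately.

\begin{lemma}\label{l:criterion}
Let $g:V_r\to V$ be a local diffeomorphism and let $\rho:V\to(0,\infty)$ be continuous. Suppose that $g(x)\to\e$ and $\rho(x)\to0$ as $x\to\e$, and that $\rho\circ g<\rho$ on $V_r$. Then $\e$ is smoothly periodic.
\end{lemma}

\begin{proof}
For large $s$, the map $g^{-1}(V_s)\to V_s$ is a proper local homeomorphism. So it is a finite covering, and it is trivial because $V_s$ is simply connected. Each sheet is a closed non-compact subset of $V$ with compact frontier, so it is a neighborhood of $\e$. There is therefore just one sheet, and $g$ restricts to a diffeomorphism between two neighborhoods of $\e$.

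For small $c>0$ the set $N=\{\rho<c\}$ lies in this sheet, and $g(N)\subset N$. On each compact set $\{c'\leq\rho\leq c\}$ the function $\rho-\rho\circ g$ has a positive minimum. So $g^k(N)\subset\{\rho<c'\}$ for large $k$, and the sets $g^k(N)$ form a neighborhood basis of $\e$. Choose $s'$ with $V_{s'}\subset N$, and restrict a high power of $g$ to $\intr V_{s'}$.
\end{proof}

\subsection{Punctures that do not accumulate on their own leaf}
The estimates below adapt the distortion arguments of R.~Sacksteder \cite{Sacksteder} and the generalized Kopell lemma of J.~Cantwell and L.~Conlon \cite{CC1}. Since $L$ need not be proper, we work with the single end $\e$.

\begin{prop}\label{p:proper}
If $L\cap Z=\emptyset$, then $\e$ is smoothly periodic.
\end{prop}

\begin{proof}
The set $V$ is properly embedded in $M\setminus Z$. For $x\in V$ let
\[
\rho(x)=\min\big(\{1\}\cup\{|t|:\varphi_t(x)\in Z\}\big).
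\]
Since $Z$ is closed and saturated, $\rho$ is positive and continuous, and it tends to $0$ at $\e$.

Let $U$ be the component of $M\setminus Z$ containing $L$, and let $\hat U$ be its metric completion. By Dippolito's decomposition \cite{Dippolito,CaC}, $\hat U$ is the union of a compact nucleus and finitely many arms, which are interval bundles over non-compact parts of boundary leaves. So either $\hat U$ is compact or it has a non-compact boundary leaf.

\medskip
\emph{Case 1: $\hat U$ is compact.} For large $r$, the connected set $V_r$ lies in a thin collar of one boundary leaf $F$. We take the collar to be a union of orbit segments and to miss $\partial V$. Reversing the flow if necessary, we may assume that $\rho(x)$ is the time the orbit of $x$ takes to reach $F$.

A plaque in the collar that meets $V$ is contained in $V$. Hence $V$ accumulates in $\hat U$ on every point of $F$. The segment from $x\in V_r$ to $F$ therefore meets $V$ in a sequence that accumulates only at $F$. Let $g(x)$ be the first point of this sequence after $x$. Then $g$ is a local diffeomorphism with $\rho\circ g<\rho$, and Lemma~\ref{l:criterion} applies.

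\medskip
\emph{Case 2: $\hat U$ has a non-compact boundary leaf $F\subset Z$.} Fix a finite atlas of charts that are products for both $\FF$ and the flow, each relatively compact in a larger such chart. Let $T$ be the disjoint union of the transversals of the larger charts. We identify plaques with their coordinates in $T$. Since $\FF$ is $C^2$, there are $\varepsilon,\kappa>0$ with the following property. When two plaques meet, the change of transverse coordinate is defined on the $\varepsilon$-neighborhood of the first, and the logarithm of its derivative is $\kappa$-Lipschitz there.

Let $Z_T,V_T\subset T$ correspond to the plaques of the larger charts that are contained in $Z$ and in $V$. The set $V_T$ is discrete and accumulates at every point of $Z_T$. Decrease $\varepsilon$ so that the plaques within distance $\varepsilon$ of $Z_T$ miss $\partial V$. Within that distance, coordinate changes preserve both $Z_T$ and $V_T$.

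For each plaque $P$ of $F$, let $I_P$ be the component of $T\setminus Z_T$ adjacent to $P$ on the side given by $\hat U$. These intervals are disjoint, so $\sum|I_P|<\infty$. Consider the graph whose vertices are the plaques of $F$ and whose edges join plaques that meet. It is infinite, connected and locally finite. After deleting finitely many vertices we find an infinite component $\PP$ for which $\sigma=\sum_{P\in\PP}|I_P|$ satisfies
\[
3\sigma<\varepsilon,\qquad e^{3\kappa\sigma}\leq2 .
\]
Coordinate changes between adjacent plaques of $\PP$ carry the intervals $I_P$ onto one another.

Fix $P_0\in\PP$, and let $J$ be the interval of length $2|I_{P_0}|$ centered at $P_0$. Let $P_0,\dots,P_k$ be a chain in $\PP$ with $P_0,\dots,P_{k-1}$ distinct. We claim that its holonomy $h$ is defined on $J$ and satisfies
\begin{equation}\label{eq:dist}
\tfrac12\,\frac{|I_{P_k}|}{|I_{P_0}|}\leq h'\leq 2\,\frac{|I_{P_k}|}{|I_{P_0}|},\qquad |h(J)|\leq3|I_{P_k}|.
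\end{equation}
If this holds for the initial subchains, then $h$ is defined on $J$ and $\log h'$ varies there by at most $3\kappa\sigma$. Since $h(I_{P_0})=I_{P_k}$, the claim follows by induction.

Let $y\in V_T$ satisfy $|y-P_0|\leq|I_{P_0}|/8$. By \eqref{eq:dist}, the point of $Z_T$ nearest to $h(y)$ lies in $h(J)$. Hence $\dist(h(y),Z_T)$ is within a factor $2$ of $\dist(y,Z_T)\,|I_{P_k}|/|I_{P_0}|$. Flow time is uniformly comparable with the transverse coordinates. So we can fix one such point $y_1$, and then a point $y_2\in V_T$ much closer to $P_0$, with the following property for all our chains:
\begin{equation}\label{eq:half}
\rho(x_2)\leq\tfrac12\rho(x_1)
\end{equation}
whenever $x_1,x_2$ are the points with coordinates $h(y_1),h(y_2)$ over a point of $P_k$. The points $y_i$ are isolated in $V_T$. So \eqref{eq:dist} also gives a constant $b>0$, independent of the chain, such that no other point of $V_T$ lies within distance $b|I_{P_k}|$ of $h(y_i)$.

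Delete finitely many more plaques, including $P_0$, and choose an infinite component $\PP'\subset\PP$ of the rest. We arrange that $\sigma'=\sum_{P\in\PP'}|I_P|$ satisfies
\[
2(e^{3\kappa\sigma'}-e^{-3\kappa\sigma'})<b .
\]
Choose a chain in $\PP$ without repetitions that starts at $P_0$ and meets $\PP'$ only in its last plaque. Choose a spanning tree of $\PP'$ rooted at that plaque. Each $P\in\PP'$ is now joined to $P_0$ by a preferred chain without repetitions. Let $h_P$ be its holonomy.

Let $P,P'\in\PP'$ be adjacent, and let $\gamma$ be the coordinate change from $P'$ to $P$. Let $A\in\PP'$ be the last common plaque of the two preferred chains. Then
\[
h_P=k_1\circ h_A,\qquad \gamma\circ h_{P'}=k_2\circ h_A,
\]
where $k_1$ and $k_2$ are holonomies of chains in $\PP'$. Both send $A$ to $P$ and $I_A$ onto $I_P$. On $h_A(J)$ their derivatives are within a factor $e^{3\kappa\sigma'}$ of $|I_P|/|I_A|$. Since $h_A(J)$ lies within distance $2|I_A|$ of $A$, the maps $k_1$ and $k_2$ differ there by less than $b|I_P|$. Both $h_P(y_i)$ and $\gamma h_{P'}(y_i)$ belong to $V_T$, so they are equal.

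Let $F'\subset F$ be the union of the plaques of $\PP'$. We can now define local diffeomorphisms $s_1,s_2:F'\to V$, by sending $w\in P$ along its orbit to the point with coordinate $h_P(y_i)$. As $w$ goes to infinity in $F$ we have $|I_P|\to0$, so $s_i(w)\to\e$.

Only finitely many plaques of $\PP'$ meet plaques of $F$ outside $\PP'$. Hence, for large $r$, the map $s_1^{-1}(V_r)\to V_r$ is a proper local homeomorphism with non-empty domain. It is a covering of a simply connected space, so it has a section $\tau$. The map $g=s_2\circ\tau$ tends to $\e$ at $\e$, and $\rho\circ g\leq\rho/2$ by \eqref{eq:half}. Lemma~\ref{l:criterion} completes the proof.
\end{proof}

\subsection{Punctures that accumulate on their own leaf}
Let $\Sigma=S^{n-1}\times\{1\}\subset V$, with collar $C=S^{n-1}\times[\frac12,\frac32]$. Lift these to pairwise disjoint sets $\Sigma_t\subset C_t$ in leaves $L_t$, for $|t|\leq\delta$, with $C_0=C$. The union of the compact leaves is closed (Haefliger; see \cite[Theorem 6.1.1]{CaC}), so we may assume that no $L_t$ is compact. The $C_t$ contain leafwise neighborhoods of the $\Sigma_t$ of a fixed radius. Therefore a compact subset of a leaf meets only finitely many $\Sigma_t$.

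The next lemma is a form of Novikov's theorem. It is close to the extension in \cite{Schweitzer} that was used in \cite{MS1}. We prove it in the form we need.

\begin{lemma}\label{l:novikov}
If some $\Sigma_c$ bounds a topological ball in its leaf, then so does $\Sigma_0$.
\end{lemma}

\begin{proof}
Assume $c>0$ and let $D$ be the ball. Consider lifts $f_t:D\to L_t$, of the form $f_t(x)=\varphi_{u_t(x)}(x)$, that extend the projection $\Sigma_c\to\Sigma_t$. Each $f_t$ is an embedding. Indeed, its number of preimages is locally constant off $\Sigma_t$ and jumps by one across $\Sigma_t$. As $L_t$ is not compact, this number is $0$ on one side and $1$ on the other.

The existence of a lift is an open condition on $t$. Let $a\geq 0$ be the infimum of those $t\in[0,c]$ for which lifts exist throughout $[t,c]$. The functions $u_t$ are monotone in $t$. If they have a finite limit at every point as $t\downarrow a$, then the local product structure shows that the limit defines a lift $f_a$. In that case $a=0$ and we are done.

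Otherwise $u_t(x)\to-\infty$ for some $x\in D$. The backward orbit of $x$ crosses some plaque $\Pi$ infinitely often. So there are $t_k\downarrow a$ with $f_{t_k}(x)\in\Pi$. For large $k$ the plaque misses $\Sigma_{t_k}$, and therefore lies in $D_k=f_{t_k}(D)$. These balls lie in one non-compact leaf, have disjoint boundaries, and have common points. So any two of them are nested.

The non-compact leaf $L_a$ meets a closed transversal $\gamma$. After moving $\gamma$ along the leaves, we may assume that it misses $\Sigma_a$ and crosses the interior of the half of $C_a$ that corresponds to $D$. For $t>a$ close to $a$, the curve $\gamma$ misses $\Sigma_t$. By transversality, the number $m$ of points of $\gamma\cap f_t(D)$ is then independent of $t$. One of these points lies in $C_t$. But the $C_t$ are disjoint, so the largest among $m+1$ of the balls $D_k$ contains $m+1$ points of $\gamma$. This is a contradiction.
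\end{proof}

\begin{prop}\label{p:recurrent}
If $L\subset Z$ and $L$ is not homeomorphic to $\R^n$, then $L$ has two ends and is a regular covering space of a closed manifold. In particular, $\e$ is smoothly periodic.
\end{prop}

\begin{proof}
\emph{Step 1: all leaves are simply connected and have two ends.} If $\Sigma_0$ bounded a ball, $L$ would be homeomorphic to $\R^n$. By Lemma~\ref{l:novikov}, no $\Sigma_t$ bounds a ball.

Let $A=\{t\in(-\delta,\delta):\Sigma_t\subset\intr V\}$. By the generalized Schoenflies theorem \cite{Brown1}, each $\Sigma_t$ with $t\in A$ separates $\partial V$ from $\e$. These spheres are therefore linearly ordered in $V$, and each has finitely many predecessors. The region between two of them is compact, and it is simply connected by van Kampen's theorem.

We have $0\in A$, and $A$ has no isolated points because $L\subset Z$. So we can choose $s\in A$ with infinitely many elements of $A$ on each side. Next choose $a<s<b$ in $A$ such that $\Sigma_a$ and $\Sigma_b$ both come after $\Sigma_s$ in $V$. Finally choose $s'\in A\cap(a,b)$ such that $\Sigma_{s'}$ comes after both of them. The region $W\subset V$ between $\Sigma_s$ and $\Sigma_{s'}$ contains $\Sigma_a\cup\Sigma_b$ in its interior.

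Cut $M$ open along $W$ and along the transverse wall $\bigcup_{a\leq t\leq b}\Sigma_t$. The boundary of the wall lies in the interior of $W$, and the boundary of $W$ lies in the interior of the wall. So the result is a compact foliated topological manifold $M'$ with convex corners. Each component of its transverse boundary is a product $\Sigma\times[t,t']$, and ends on the tangential boundary. Each tangential boundary leaf is a region of $W$ between two of the spheres. Every component of $M'$ has such a leaf, since $M$ is connected.

Cap each transverse boundary component with a product $D^n\times[t,t']$. The boundary leaves become closed and simply connected. By Reeb's global stability theorem, which holds for topological foliations \cite{HH}, each component of the capped manifold is the product of a boundary leaf with an interval. So every leaf of $M'$ is compact and simply connected, with exactly two boundary spheres.

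It follows that every leaf of $\FF$ is a chain of such pieces glued along spheres $\Sigma_t$. No $L_t$ is compact, so each chain is infinite in both directions. This completes Step 1.

\medskip
\emph{Step 2: the covering.} We follow D.~Tischler's approximation argument \cite{Tischler}. By Step 1, $\FF$ has no holonomy. By Sacksteder's theorem \cite{Sacksteder} (see also \cite[Chapter 9]{CaC}), a $C^2$ foliation without holonomy has an invariant transverse measure that is locally finite, has no atoms, and is positive on open arcs.

Integrating this measure gives a continuous function $f$ on the universal cover $\widetilde M$. It is constant on leaves and strictly increasing along orbits. It satisfies $f\circ\gamma=f+\chi(\gamma)$ for a homomorphism $\chi:\pi_1M\to\R$. By compactness, $f\circ\varphi_1-f\geq c$ for some $c>0$. So each orbit in $\widetilde M$ meets each level of $f$ exactly once. The levels are therefore connected, and each is a leaf.

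Since $L$ is simply connected, one level is a copy of $L$. This identifies $L$ with the orbit space of the flow on $\widetilde M$. Thus $\pi_1M$ acts on $L$ by diffeomorphisms.

Choose a smooth closed $1$-form $\beta$ on $M$ whose value on the generator of the flow has modulus less than $c/2$, and such that $\chi'=\chi+[\beta]$ has discrete image. Let $f_1$ be the sum of $f$ and a primitive of $\beta$ on $\widetilde M$, and put
\[
f_2=\int_0^1 f_1\circ\varphi_s\,ds .
\]
Then $f_2\circ\gamma=f_2+\chi'(\gamma)$, and the derivative of $f_2$ along the flow is at least $c/2$. Hence $f_2^{-1}(0)$ is also homeomorphic to the orbit space. The group $\Gamma=\ker\chi'$ acts on it freely and properly. The quotient is a fiber of the map from $M$ to a circle induced by $f_2$, so it is compact.

Thus $\Gamma$ acts freely, properly and cocompactly on $L$. Since $L$ has two ends, $\Gamma$ has an infinite cyclic subgroup of finite index that fixes both ends. A suitable power of a generator, restricted to $\intr V$, satisfies Definition~\ref{d:periodic}.
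\end{proof}

\subsection{Proof of Theorem~\ref{main} and Corollary~\ref{cor}}
If $\e$ is not smoothly periodic, Proposition~\ref{p:proper} gives $L\subset Z$. So $L$ is not proper, and by Proposition~\ref{p:recurrent} it is homeomorphic to $\R^n$. This proves Theorem~\ref{main}.

Part (1) of the corollary follows because Taubes like ends are not periodic.

For (2), let $Y$ be such a leaf. All of its finitely many ends are periodic. Cut each end off along a smooth hypersurface, and replace its map $h$ by a power that sends the part cut off into its own interior. This presents $Y$ as a compact smooth manifold with finitely many infinite stacks attached. Each stack repeats one compact cobordism with one gluing map. There are countably many compact smooth manifolds and countably many isotopy classes of gluing maps, so there are countably many $Y$.

For (3), only the smoothings of $\R^4$ in $\mathcal Y$ remain. By Theorem~\ref{main}, such a leaf would be non-proper. It would then contain infinitely many disjoint lifts of an arbitrarily large topological ball. As shown in \cite[\S2]{MS1} using \cite[Theorem 5.3]{Taylor}, this contradicts the finiteness of its Taylor index. \qed

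\section{Exotic manifolds which are leaves}

\subsection{Proof of Theorem~\ref{exotic}}
The intrinsic properties of $\RR_*$ are given by Proposition~\ref{p:Rstar}. For the foliations we use Reeb's spinning construction.

Let $DX$ be the double of $X$. Choose a smooth function $t$ on $DX$ that is positive on $\intr X$ and negative on the other half, with $0$ as a regular value. Choose a smooth map $b:DX\to\R/\Z$ that classifies the cover $\widetilde X$ on each half. Let $\theta\in\R/\Z$ be the circle coordinate on $DX\times S^1$.

(1) For irrational $\lambda$, put
\[
\omega=t^2(d\theta-\lambda\,db)-dt .
\]
This form is smooth and nowhere zero. Where $t\neq0$, the form $\omega/t^2=d(\theta+1/t)-\lambda\,db$ is closed, so $\omega$ is integrable. The hypersurface $\partial X\times S^1$ is a compact leaf. The other leaves are the multivalued graphs $\theta=\lambda b-1/t+\mathrm{const}$ over the two open halves. As $\lambda$ is irrational, each is diffeomorphic to the infinite cyclic cover $\RR_*$ of $\intr X$.

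(2) Put instead
\[
\omega'=t^2\big(d\theta-\sin^2(\pi(\theta+1/t))\,db\big)-dt .
\]
This form extends across $t=0$ as a nowhere zero Lipschitz form, and $\{t=0\}$ is an integral manifold. Off this hypersurface it is a multiple of $d\psi-\sin^2(\pi\psi)\,db$, where $\psi=\theta+1/t$, so it is smooth and integrable there. Lipschitz vector fields have unique integral curves, which depend continuously on the initial point. So $\ker\omega'$ is tangent to a $C^{1,0}$ foliation.

The set $\Omega=\{t>0,\ \psi\neq0\}$ is identified with $\intr X\times\R$ by the coordinate $u=-\cot(\pi\psi)/\pi$. There $\omega'$ is a multiple of $du-db$. Thus the leaves in $\Omega$ are the fibers of the fibration $u-b:\Omega\to\R/\Z$, and they are copies of $\RR_*$.

The fibers are connected and oriented, so there is a section with a neighborhood $D^4\times S^1$ foliated by disks. Replace this neighborhood by $(\C P^2\setminus\intr D^4)\times S^1$. The fibers become copies of $\C P^2\#\RR_*$. This manifold has a non-periodic puncture and is not homeomorphic to $\R^4$. By Theorem~\ref{main} it is not a leaf of any $C^2$ codimension one foliation. \qed

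\subsection{Proof of Theorem~\ref{all}}
We place the given manifold $L$ in a closed manifold $B$ and take the graph of a map from $L$ to a group of similarities. The graph will be asymptotic to orbits of groups of translations.

\medskip
\emph{The base.} Let $\xi_0$ be the tautological bundle over the Grassmannian $\mathit{Gr}$ of $n$-planes in $\R^{2n+1}$. Choose a bundle $\eta$ with $T\mathit{Gr}\oplus\eta\cong\xi_0\oplus\R^k$ for some $k$. Let $B$ be the sphere bundle obtained by compactifying the fibers of $\eta\oplus\R^{2n+1}$, and let $\xi$ be the pullback of $\xi_0$ to $B$.

Choose an embedding $j:L\to\R^{2n+1}$. Its Gauss map, the zero section of $\eta$ and $j$ itself together embed $L$ in $B$. We have
\[
\xi|_L\cong TL,\qquad TB|_L\cong TL\oplus\R^q,\qquad q=k+2n+1 .
\]
The normal bundle of $L$ is stably trivial and has rank $q>n$, so it is trivial. We obtain an open set $O\cong L\times\R^q$ in $B$. Let $\mathcal G$ be its foliation by the sets $L\times\{s\}$. Then $T\mathcal G\cong\xi|_O$.

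Put $N=4n+2$ and write $\R^N=\R^{2n+1}\oplus\R^{2n+1}$. Regard $\xi$ as a subbundle of $B\times\R^N$ lying in the first summand. Define $f:O\to\R^N$ by $f(x,s)=(0,j(x))$. The subbundles $\xi|_O$ and $df(T\mathcal G)$ of $O\times\R^N$ are isomorphic and mutually orthogonal. Choose an isometry $\iota$ from the first to the second.

Define $G:O\to SO(N)$ to be $\iota$ on the first subbundle, $-\iota^{-1}$ on the second, and the identity on the orthogonal complement of their sum. Define an isomorphism $a:\xi|_O\to T\mathcal G$ by $df(a(u))=Gu$.

\medskip
\emph{The fiber.} Let $\Gamma$ be a cocompact lattice in $SO_0(N+1,1)$; such lattices exist by \cite{Borel}. Put
\[
Y=\Gamma\backslash SO_0(N+1,1),\qquad M_n=B\times Y .
\]
The closed manifold $M_n$ depends only on $n$. The group of orientation preserving similarities of $\R^N$ is a subgroup of $SO_0(N+1,1)$, and it acts locally freely on $Y$ from the right. Through left invariant vector fields, its Lie algebra
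\[
\mathfrak s=\R^N\oplus\R\oplus\mathfrak{so}(N)
\]
is a trivial subbundle of $TY$. The three summands correspond to translations, dilations and rotations.

\medskip
\emph{The foliation.} Given a smooth function $w>0$ on $O$, let $\Psi(x)$ be the similarity $z\mapsto w(x)G(x)z+f(x)$. Then
\[
\Psi^{-1}d\Psi=\big(w^{-1}G^{-1}df,\ w^{-1}dw,\ G^{-1}dG\big).
\]
Foliate $O\times Y$ by the sets $L\times\{s\}\times\{p\}$, and push this foliation forward by the diffeomorphism $(x,p)\mapsto(x,p\Psi(x))$. The new leaves are embedded copies of $L$. Their tangent vectors are the vectors $(v;\Psi^{-1}d\Psi(v))$ with $v\in T\mathcal G$. Writing $v=w\,a(u)$, we see that the tangent space at $(x,p)$ is
\begin{equation}\label{eq:plane}
\{(0;u,0,0)+\alpha_w(u):u\in\xi_x\}\subset T_xB\oplus\mathfrak s,
\end{equation}
where
\[
\alpha_w(u)=\big(w\,a(u);\ 0,\ dw(a(u)),\ w\,G^{-1}dG(a(u))\big).
\]

The bundle map $\alpha_w$ makes sense for any smooth function $w$ on $O$. It is linear in $w$ and vanishes off the support of $w$. Let $\{\chi_i\}$ be a locally finite partition of unity on $O$ with compact supports. Extend each $\alpha_{\chi_i}$ by zero to $B$, and choose $c_i>0$ with $c_i\|\alpha_{\chi_i}\|_{C^i}\leq2^{-i}$. For $w=\sum c_i\chi_i$, the series $\sum c_i\alpha_{\chi_i}$ converges in $C^\infty(B)$. Its sum equals $\alpha_w$ on $O$ and vanishes elsewhere. Formula \eqref{eq:plane} therefore defines a $C^\infty$ field of $n$-planes on all of $M_n$.

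Over a point $x\notin O$, this field is tangent to the orbits in $\{x\}\times Y$ of the abelian group of translations $\xi_x$. So an integral manifold passes through every point of $M_n$. By the Frobenius theorem the field defines a $C^\infty$ foliation. The closed set $(B\setminus O)\times Y$ is a union of integral manifolds, so it is saturated. The embedded copies of $L$ in $O\times Y$ are therefore entire leaves, and they are proper. \qed

\section{Final comments}

The manifold $X$ also bears on the question whether an exotic $\R^4$ can cover a closed manifold \cite[Problem 4.79]{Kirby}. Unlike the examples of \cite{Verjovsky}, the following one does not require an exotic sphere. Our use of the reflection trick is modeled on \cite{DHHRS}.

\begin{prop}
There is a closed smooth $4$-manifold whose universal cover is an exotic $\R^4$.
\end{prop}

\begin{proof}
Apply the reflection group trick of M.~Davis \cite{Davis} to $X$. It produces a closed smooth manifold $M$ with a covering space that is an increasing union of compact domains $P_k$. Here $P_1=X$, and $P_{k+1}$ is obtained from $P_k$ by gluing a copy of $\pm X$ along a PL $3$-disk in the boundary \cite[\S3]{DHHRS}. We may work in the PL category, which is equivalent to the smooth one in this dimension.

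Lifting this decomposition, we see that every compact subset of the universal cover $\widetilde M$ lies in the interior of a finite boundary connected sum of copies of $\pm\widetilde X$. One summand is a fixed lift of $P_1$. Such an interior is an end sum of copies of $\pm\RR_*$, so it is homeomorphic to $\R^4$. By \cite{Brown2}, $\widetilde M$ is homeomorphic to $\R^4$.

The compact pieces $X_m$ of $\widetilde X$ embed in $B^4$, so a boundary connected sum with $\pm X_m$ can be carried out inside an external collar. Now fix a compact set $K\subset\RR\subset\RR_*\subset\widetilde M$. Together with Proposition~\ref{p:Rstar}(2), this shows that each compact domain of $\widetilde M$ containing $K$ embeds in $\RR$ by the identity on $K$. If $\widetilde M$ were standard, every such $K$ would lie in a ball in $\RR$, and $\RR$ would be standard. This contradicts Theorem~\ref{t:EHL}.
\end{proof}

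Three questions are left open. First, Theorem~\ref{main} does not decide which exotic $\R^4$'s are non-proper leaves in codimension one. In particular, we do not know whether a Taubes like $\R^4$ of infinite Taylor index can be one. Second, Theorem~\ref{exotic}(2) shows that a non-periodic puncture is not an obstruction in class $C^{1,0}$, but its example is not in $\mathcal Y$. Whether a member of $\mathcal Y$ can be a $C^{1,0}$ leaf in codimension one remains unknown. Third, the codimension in Theorem~\ref{all} is large, and it would be interesting to know whether codimension two is enough.

\end{document}
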